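\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\cInd}{c-Ind}
\newcommand\FF{\mathbb F}
\newcommand\QQ{\mathbb Q}
\newcommand\ZZ{\mathbb Z}
\newcommand\bA{\mathbb A}
\newcommand\bO{\mathbb O}
\newcommand\cO{\mathcal O}
\newcommand\cB{\mathcal B}
\newcommand\cD{\mathcal D}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cV{\mathcal V}
\newcommand\sT{\mathsf T}
\newcommand\fl{\mathfrak l}
\newcommand\fm{\mathfrak m}
\newcommand\hG{\widehat G}
\newcommand\hL{\widehat L}
\newcommand\hT{\widehat T}
\newcommand\hth{\widehat\theta}
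\newcommand\hxi{\widehat\xi}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The multiplicity formula for Deligne--Lusztig packets]{The multiplicity formula for Deligne--Lusztig packets over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The cohomology of the closed Drinfeld stratum attaches supercuspidal representations to characters of unramified elliptic tori. We determine when the representations attached to the local components of a Hecke character fit together into a cusp form. We work over a global function field whose characteristic does not divide the order of the Weyl group, with a generic Hecke character for which finitely many abelian central $L$-values are nonzero. We prove that the cuspidal multiplicity is one if the local tori come from a global torus, and zero otherwise. This is Arthur's multiplicity formula for these packets. The group may be exceptional or anisotropic, and there is no condition on the size of the constant field.
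\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A Hecke character of a quadratic field gives rise to an automorphic form on $\GL_2$, whose local components are built from the local components of the character. On $\SL_2$ one must also choose, at each place, a conjugacy class of embeddings of the torus. Labesse and Langlands \cite{LL} discovered that only some of these choices lead to automorphic representations. The conjectural generalization of their result to all reductive groups is the multiplicity formula of Kottwitz \cite{Kot} and Arthur \cite{Art}.

For an unramified elliptic torus in a general group, the local representations are provided by Lusztig's $p$-adic version of Deligne--Lusztig induction \cite{Lus}. Chan and Ivanov \cite{CI} introduced the Drinfeld stratification of the relevant varieties and computed the cohomology of its closed stratum for inner forms of $\GL_n$. They used it in \cite{CI2} to relate Lusztig's construction to the local Langlands correspondence. The local theory has since been extended to general groups by Nie \cite{Nie}, Ivanov--Nie \cite{IN} and Liu--Nie \cite{LN}, among others, and Cotner--Feng \cite{CF} compared the Fargues--Scholze and Kaletha parameters of such representations.

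Much less is known globally, even over function fields. For split groups, Coxeter tori and everywhere unramified characters, cusp forms are constructed in \cite{BHKT} from the geometric Eisenstein series of \cite{BG}. The everywhere unramified spectrum is also accessible through geometric Langlands theory; see \cite{GLR}. With ramification, V.~Lafforgue \cite{Laf} attaches parameters to cusp forms, but his theorem neither produces cusp forms nor bounds their multiplicities.

In this paper we prove a multiplicity formula for the representations coming from the closed Drinfeld stratum. Let $T$ be an anisotropic torus over $\FF_q$ and let $\theta$ be a Hecke character of $T$ over a function field $K$. Let $G$ be a reductive group over $K$ in which $T$ embeds locally as a maximal torus. A choice $\cD$ of local embeddings determines a representation $\pi(\cD,\theta)$ of $G(\bA)$. Our main result (Theorem \ref{t:main}) says that its multiplicity in the cuspidal spectrum is
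\[
\mu(\cD,\theta)=\begin{cases}1&\text{if the local embeddings come from a global one,}\\ 0&\text{otherwise.}\end{cases}
\]
We assume that $p$ does not divide the order of the Weyl group, that $T$ stays anisotropic and $\theta$ is generic at the ramified places, and that the Hecke $L$-functions attached to $\theta$ and the coroots of $G$ have nonzero central values. The last hypothesis is a real restriction, and we discuss it in Section \ref{s:conj}. It can be verified in large families (Corollary \ref{c:P1}). We know of no earlier multiplicity formula for wildly ramified parameters which applies to all types of groups.

The proof is by induction on $G$ and does not use the stabilization of the trace formula. Suppose that $T(\FF_q)$ contains a noncentral element $s$ of large prime order $\ell$. The Brauer homomorphism of Treumann--Venkatesh \cite{TV} relates automorphic forms modulo $\ell$ on $G$ and on the centralizer of $s$. We observe that it yields an exact identity of traces in characteristic zero, in which all forms with congruent Hecke eigenvalues are counted together (Proposition \ref{p:smith}). If the relevant $L$-values are prime to $\ell$, then all these forms come from $T$ (Proposition \ref{p:rigid}); this is an instance of Hida's principle that the adjoint $L$-value controls congruences. Every term of the identity then has the same sign, and we obtain the multiplicity formula on average over the twists of $\theta$ of $\ell$-power order.

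Such a prime $\ell$ need not exist over $\FF_q$, but it exists over $\FF_{q^m}$ for suitable $m$. In Section \ref{s:descent} we return to $m=1$. As in the work of Drinfeld \cite{Dri} and Deligne \cite{Del15} on counting local systems, traces of Hecke operators are power sums in $m$. We construct a Hecke operator which isolates the parameter of $\theta$ and conclude with the Skolem--Mahler--Lech theorem.

\section{Notation}

Let $C$ be a smooth projective geometrically connected curve over a finite field $\FF_q$ of odd characteristic $p$. Let $K$ be its function field and $\bA$ its ring of ad\`eles. Fix a finite nonempty set $S$ of places, and put $U=C\smallsetminus S$ and $\bO^S=\prod_{x\in U}\cO_x$. We write $K^{(m)}=K\FF_{q^m}$ and
\[
\Gamma_m=\pi_1(U_{\FF_{q^m}}),\qquad \Gamma_\infty=\pi_1(\overline U),\qquad\text{where }\overline U=U_{\overline\FF_q}.
\]
For $v\in S$, let $P_v\subset I_v$ be the wild inertia and inertia groups. The letter $F$ denotes Frobenius.

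Let $T$ be an anisotropic torus over $\FF_q$. Frobenius acts on $\Lambda=X_*(T)$ by an automorphism $\varphi$ of finite order $n$ without nonzero fixed vectors. \emph{We assume that the degree of every $v\in S$ is prime to $n$.} Then $T$ is anisotropic over $K_v$, and $T(K_v)=\sT_v\times T_v^+$, where $\sT_v$ is the group of points over the residue field and $T_v^+$ is pro-$p$. Put $\sT=\prod_{v\in S}\sT_v$.

A \emph{group of type $T$} over $K$ or $K_v$ is a connected reductive group $G$ together with a Galois-stable conjugacy class of embeddings of $T$ as a maximal torus over a separable closure. These embeddings are called \emph{admissible}. They determine a root system $\Phi\subset X^*(T)$ with Weyl group $W$, and they identify $\hT$ with a maximal torus of $\hG$. \emph{We always assume that $p\nmid\#W$.} The center of $G$ is anisotropic, so we never need to fix a central character. Over $K$, the Hasse principle $\ker^1(K,G)=1$ holds. Indeed, $\ker^1(K,G)$ is dual to $\ker^1(K,Z(\hG))$ \cite{Kot,Tha}, which vanishes by Chebotarev's theorem because the Galois group acts through a cyclic quotient.

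Representations have coefficients in $\overline\QQ\subset\mathbb C$, and we use the positive square root of $q$ in the Satake isomorphism. The letter $\fl$ denotes a place of $\overline\QQ$ above a prime $\ell\neq p$.

\section{Deligne--Lusztig packets}

\subsection{Generic characters}

By class field theory, a character $\xi$ of $T(K_v)$ defines a homomorphism $\hxi\colon I_v\to\hT$, and $\hxi$ determines $\xi$. By a \emph{Hecke character} we mean a character $\theta$ of the compact group $T(K)\backslash T(\bA)/T(\bO^S)$. Let
\[
\sigma_\theta\colon\Gamma_1\to{}^LG
\]
be the composition of its parameter with the $L$-embedding which sends Frobenius to the Tits lift of $\varphi$. The $2n$th power of this lift is trivial, so $\sigma_\theta$ restricts to the homomorphism $\hth\colon\Gamma_{2n}\to\hT$ attached to $\theta\circ\Nm$. For $\alpha\in\Phi$, let $\theta_\alpha=\alpha^\vee\circ\hth$, which we view as a Hecke character of $K^{(2n)}$.

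\begin{definition}
An element $a\in\hT$ is \emph{generic} if $a^i$ has trivial stabilizer in $W$ for $1\le i\le\#W$. A character $\xi$ of $T(K_v)$ is \emph{generic} if $\hxi(P_v)$ contains a generic element. A Hecke character is \emph{generic} if it is generic at every $v\in S$.
\end{definition}

The centralizer in $\hG$ of a generic element is $\hT$. If $p>\#W$, then $\xi$ is generic as soon as $\hxi|_{P_v}$ has trivial stabilizer in $W$, since a $p$-group is not a union of fewer than $p$ proper subgroups.

\begin{lemma}\label{l:conj}
\begin{enumerate}[label=(\alph*)]
\item Let $\rho\colon\Gamma\to\hT$ and $\rho'\colon\Gamma\to\hG$ be group homomorphisms such that $\rho'(\gamma)$ is conjugate to $\rho(\gamma)$ for all $\gamma$. If $\rho'(\gamma_0)=\rho(\gamma_0)$ is generic for some $\gamma_0$, then $\rho'=\rho$.
\item Let $\theta$ be generic. A parameter $\sigma\colon\Gamma_1\to{}^LG$ which agrees with $\sigma_\theta$ on $\Gamma_\infty$ is $\hT$-conjugate to $\sigma_\theta$.
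\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $a=\rho(\gamma_0)$. The two maps have the same kernel, so $\rho'(\Gamma)$ is abelian and lies in the centralizer $\hT$ of $a$. For $0\le i\le\#W$ we have $a^i\rho'(\gamma)=w_i(a^i\rho(\gamma))$ with $w_i\in W$. Two of the $w_i$ coincide, say $w_i=w_{i'}$. This element fixes $a^{i-i'}$, so it is trivial.

(b) For a lift $F\in\Gamma_1$ of Frobenius, $\sigma(F)\sigma_\theta(F)^{-1}$ centralizes $\hth(\Gamma_\infty)$ and hence lies in $\hT$. Now use that $1-\varphi$ is surjective on $\hT$.
\end{proof}

\subsection{The local representations}\label{s:local}

Let $G$ be of type $T$ over $K_v$, let $j\colon T\to G$ be an admissible $K_v$-embedding, and let $y$ be the corresponding point of the building. Let $\xi$ be generic. The depth $r_\alpha$ of $\alpha^\vee\circ\hxi$ is positive for all $\alpha\in\Phi$, so the Howe factorization of $\xi$ \cite[Section 3.6]{Kal} starts with $T$ itself. The associated subgroups $J_+\subset J$ of Yu \cite{Yu} are the rational points of the groups generated by the pro-unipotent part of $T$ and the root subgroups $U_{\alpha,y,r_\alpha/2+}$, respectively $U_{\alpha,y,r_\alpha/2}$.

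The character $\xi|_{T_v^+}$ extends to a character $\psi_\xi$ of $J_+$, through the commutative quotient by the subgroup generated by the root subgroups. The quotient $J/J_+$ is a symplectic space. It is a form of the sum of one root line for each $\alpha$ in a certain subset $\Phi^\xi\subset\Phi$. For $t\in\sT_v$, put
\[
w_G(t)=(-1)^{o(t)}q_v^{e(t)/2},
\]
where $q_v=q^{\deg v}$, where $e(t)$ is the number of $\alpha\in\Phi^\xi$ with $\alpha(t)=1$, and where $o(t)$ is the number of Frobenius orbits on the rest of $\Phi^\xi$. Note that $w_G(t)\ne0$.

\begin{proposition}\label{p:local}
The Heisenberg representation of $J$ lying over $\psi_\xi$ extends to a representation $\kappa_\xi$ of $\sT_vJ$ with
\[
\Tr(t;\kappa_\xi)=\xi(t)\,w_G(t)\qquad\text{for all }t\in\sT_v.
\]
The representation $\pi(j,\xi)=\cInd_{\sT_vJ}^{G(K_v)}\kappa_\xi$ is irreducible and supercuspidal, and its $\psi_\xi$-eigenspace is $\kappa_\xi$. The representation $\cInd_{J_+}^{G(K_v)}\psi_\xi$ is a finite direct sum of representations $\pi(j,\xi\delta)$, where $\delta$ is a character of $\sT_v$.
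\end{proposition}

\begin{proof}
The first assertion is \cite[Theorem 4.1, Proposition 4.3]{LN}. By \cite[Proposition 4.1, Theorem 9.4]{Yu}, the elements of $G(K_v)$ which intertwine $\psi_\xi$ are those of $\sT_vJ$. The induction of $\psi_\xi$ to $\sT_vJ$ is a sum of the $\kappa_{\xi\delta}$, so the rest follows from Mackey's formula.
\end{proof}

\begin{remark}
By \cite{Nie,LN}, the representation $\pi(j,\xi)$ is the compact induction of $\pm H_c^*(X_h)[\xi]$, where $X_h$ is the parahoric Deligne--Lusztig variety of $j(T)$ and a convex Borel subgroup. By \cite{IN}, one may replace $X_h$ by its closed Drinfeld stratum. Only Proposition \ref{p:local} is used below.
\end{remark}

\subsection{Coherent data}

\begin{definition}
A \emph{datum} $\cD=(G,(j_v)_{v\in S})$ consists of a reductive group scheme $G$ over $U$ whose generic fiber is of type $T$, and an admissible $K_v$-embedding $j_v$ for each $v\in S$. It is \emph{coherent} if there is an admissible $K$-embedding which is $G(K_v)$-conjugate to $j_v$ for each $v\in S$, and $G(K_x)$-conjugate to an embedding over $\cO_x$ for each $x\in U$. Put $\nu(\cD)=1$ if $\cD$ is coherent and $\nu(\cD)=0$ otherwise.
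\end{definition}

We extend $G$ to a group scheme $\cG$ over $C$ by using at $v\in S$ the parahoric model attached to $j_v(T)$.

\begin{lemma}\label{l:gerbe}
There is a class $\epsilon_\cD\in\Lambda/(\varphi-1)\Lambda$ which vanishes if and only if $\cD$ is coherent. If $m$ is prime to $n$ and to the degrees of the places in $S$, then base change to $K^{(m)}$ does not change $\nu(\cD)$.
\end{lemma}

\begin{proof}
Consider pairs consisting of a $\cG$-torsor and an embedding of $T$ into its automorphism group, which are locally isomorphic to $j_v$ at $v\in S$ and to an admissible embedding over $U$. They form a gerbe over $C$ banded by $T$. A global $\cG$-torsor is trivial over each completed local ring by Lang's theorem, and hence over $K$ by the Hasse principle. Since $T$ has trivial $H^1$ over these local rings, the gerbe is neutral exactly when $\cD$ is coherent. By the theorems of Tsen and Lang, $H^2(C,T)$ embeds in $H^1(\FF_q,\Lambda)=\Lambda/(\varphi-1)\Lambda$, and we let $\epsilon_\cD$ be the class of the gerbe. This group is killed by $n$, so the second assertion follows by restriction and corestriction.
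\end{proof}

\subsection{The multiplicity formula}

Let $\cD$ be a datum and $\theta$ a generic Hecke character. For $x\in U$, let $\pi_x$ be the $G(\cO_x)$-spherical representation with Satake parameter $\sigma_\theta(F_x)$. Define
\[
\pi(\cD,\theta)=\bigotimes_{v\in S}\pi(j_v,\theta_v)\otimes{\bigotimes_{x\in U}}'\pi_x,
\]
and let $\mu(\cD,\theta)$ be its multiplicity in the space of cusp forms on $G(K)\backslash G(\bA)$.

\begin{theorem}\label{t:main}
Let $\cD$ be a datum and let $\theta$ be a generic Hecke character such that
\begin{equation}\label{e:H}
L(\tfrac12,\theta_\alpha)\neq0\qquad\text{for all }\alpha\in\Phi.
\end{equation}
Then $\mu(\cD,\theta)=\nu(\cD)$.
\end{theorem}

The centralizer of $\sigma_\theta$ is the finite group $\mathcal S=\hT^\varphi$, whose character group is $\Lambda/(\varphi-1)\Lambda$. Twisting $j_v$ by a class in $H^1(K_v,T)$ changes $\epsilon_\cD$ by the image of that class in $H^2(C,T)$. So the theorem takes the form predicted in \cite{Kot,Art}:
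\[
\mu(\cD,\theta)=\frac1{\#\mathcal S}\sum_{z\in\mathcal S}\epsilon_\cD(z).
\]

Each $\theta_\alpha$ is ramified at all points of $S$, so its $L$-function is a polynomial computed by $H^1(\overline U,\theta_\alpha)$. Let $\cB$ be the set of eigenvalues of $F^{2n}$ on these spaces, for all $\alpha\in\Phi$. They have absolute value $q^n$, and \eqref{e:H} says that $q^n\notin\cB$.

\begin{corollary}\label{c:P1}
Let $C=\mathbb P^1$, let $S$ consist of rational points, and assume that $p>\#W$. Let $f\in\Lie(T)^*\otimes\cO(U)$. Assume that at each $v\in S$, the order $d_v$ of the pole of $f$ is an odd divisor of $p-1$, and the leading coefficient is nonzero on every coroot. Fix a nontrivial character $\psi_0$ of $\FF_q$ and put
\[
\theta(t)=\psi_0\Big(\sum_x\Tr\operatorname{Res}_x\langle f,d\log t_x\rangle\Big).
\]
Then $\mu(\cD,\theta)=\nu(\cD)$ for every datum $\cD$ with root system $\Phi$.
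\end{corollary}

\begin{proof}
The character $\theta_\alpha$ is the Artin--Schreier character of the rational function $\langle f,\alpha^\vee\rangle$, so no reflection fixes $\hth|_{P_v}$. As $p\nmid\#W$, the stabilizer of $\hth|_{P_v}$ is generated by reflections. Hence $\theta$ is generic. By \cite[Theorem 1.1]{Zhu}, the Newton polygon of the $L$-function of $\theta_\alpha$ equals its Hodge polygon, whose slopes are of the form $i/d_v$. None of them is $1/2$, so \eqref{e:H} holds.
\end{proof}

The rest of the paper, up to Section \ref{s:conj}, proves Theorem \ref{t:main} by induction on $\#\Phi$, for all $q$ at once. If $\Phi$ is empty, then $G=T$ and both sides equal $1$.

\subsection{Langlands parameters}\label{s:params}

We use the following results, for each place $\fl$. Class field theory is normalized so that they give the parameter of a character when $G=T$.
\begin{enumerate}[label=(P\arabic*)]
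\item\label{P1} A cuspidal representation $\Pi$ with a nonzero $G(\bO^S)$-fixed vector has a continuous parameter $\sigma_\Pi\colon\Gamma_1\to{}^LG(\overline\QQ_\ell)$ which gives its Satake parameter at every $x\in U$ \cite[Th\'eor\`eme 12.3]{Laf}. We choose one.
\item\label{P2} An irreducible representation $\pi$ of $G(K_v)$ has a semisimple parameter $\sigma_\pi$, and $\sigma_{\Pi_v}$ is the semisimplified restriction of $\sigma_\Pi$. For $\gamma\in I_v$ and a representation $V$ of $\hG$, the number $\Tr(\sigma_\pi(\gamma);V)$ is the eigenvalue on $\pi$ of an element of the $\fl$-integral Bernstein center \cite[Th\'eor\`emes 0.1, 1.1, Section 8]{GL}.
\item\label{P3} If $\pi$ is a local component of a cuspidal representation, then the algebraic number $\Tr(\sigma_\pi(\gamma);V)$ does not depend on $\fl$. This follows from \ref{P1} and \ref{P2}, because compatible systems on a curve are compatible up to semisimplification at every place \cite[Th\'eor\`eme 9.8]{Del73}.
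\end{enumerate}

\section{Smith theory}

In this section $\Phi\neq\varnothing$. We call a prime $\ell>2n\#W$ \emph{suitable} if the multiplicative order of $q$ modulo $\ell$ equals the order of an eigenvalue of $\varphi$ on the coroot lattice. In that case $q^n\equiv1\pmod\ell$, and $q\varphi-1$ is singular on the coroot lattice modulo $\ell$. Since the Cartan matrix is invertible modulo $\ell$, there is an element $s\in T(\FF_q)$ of order $\ell$ on which some root is nontrivial. We fix such an $s$ and also view it diagonally in $\sT$.

\subsection{The centralizer of $s$}

Let $\cD$ be a datum. Consider pairs $(\gamma,g)\in G(K)\times G(\bA)$ such that
\begin{equation}\label{e:pair}
g_v^{-1}\gamma g_v=j_v(s)\quad(v\in S),\qquad g_x^{-1}\gamma g_x\in G(\cO_x)\quad(x\in U).
\end{equation}
Suppose there is one. As $\ell>\#W$, the centralizer $L$ of $\gamma$ is connected and is a proper twisted Levi subgroup. It is of type $T$, its admissible embeddings being those of $G$ which send $s$ to $\gamma$. The hyperspecial subgroups $L(K_x)\cap g_xG(\cO_x)g_x^{-1}$ and the embeddings $g_vj_vg_v^{-1}$ define a datum $\cD_s$ with group $L$.

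\begin{lemma}\label{l:pair}
If \eqref{e:pair} has no solution, then $\nu(\cD)=0$. Otherwise $\gamma$ is unique up to $G(K)$-conjugacy, the solutions $g$ for a given $\gamma$ form one double coset $L(\bA)gG(\bO^S)$, and $\nu(\cD_s)=\nu(\cD)$.
\end{lemma}

\begin{proof}
Two geometrically conjugate elements of order $\ell$ in $G(\cO_x)$ are $G(\cO_x)$-conjugate, because their transporter is a torsor under a smooth group scheme with connected fibers. This gives the assertion about $g$. It also shows that any two elements $\gamma$ are conjugate everywhere locally, and hence globally since $\ker^1(K,L)=1$. Finally, if $j$ is an embedding as in the definition of coherence, then $\gamma=j(s)$ satisfies \eqref{e:pair}, and the assertion about $g$ shows that $j$ makes $\cD_s$ coherent. The converse is clear.
\end{proof}

\subsection{An identity of traces}

For each $v\in S$, choose an open pro-$p$ subgroup $H_v\subset G(K_v)$ normalized by $\sT_v$ and a $\sT_v$-invariant character $\psi_v$ of $H_v$. We assume that $(H_v,\psi_v)$ is of the form $(J_+,\psi_\xi)$ for at least one $v$. Let $\cO$ be the ring of integers of a large finite extension of $\QQ_\ell$. Let $M_G$ be the module of $\cO$-valued functions on $G(K)\backslash G(\bA)/G(\bO^S)$ which transform under $H=\prod H_v$ by $\psi=\prod\psi_v$. By Proposition \ref{p:local} these functions are cuspidal. So they have compact support and $M_G$ has finite rank. The group $\sT$ acts on $M_G$.

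Define $M_L$ in the same way from $\cD_s$ and the groups $L(K_v)\cap g_vH_vg_v^{-1}$, and put $M_L=0$ if \eqref{e:pair} has no solution. Note that the centralizer of $s$ in $J_+$ is the group $J_+$ for $L$.

Let $\cH$ be the tensor product of the spherical Hecke algebras of $G$ over $\cO$ at the places $x\in U$ of degree divisible by $2n$. At such a place $G$ is split and $L$ is a Levi subgroup. We let $\cH$ act on $M_L$ by the normalized constant term map, which corresponds to restriction from $\hG$ to $\hL$.

\begin{proposition}\label{p:smith}
For every maximal ideal $\fm\subset\cH$ of residue characteristic $\ell$ and every $t\in\sT$ of order prime to $\ell$,
\[
\Tr(st;M_{G,\fm})=\Tr(t;M_{L,\fm}).
\]
\end{proposition}

\begin{proof}
Put $H'=\prod\ker\psi_v$ and $Y_G=G(K)\backslash G(\bA)/G(\bO^S)H'$, and define $Y_L$ similarly. The class of $g$ is fixed by $s$ if and only if the finite group $G(K)\cap gG(\bO^S)H'\langle s\rangle g^{-1}$ surjects onto $\langle s\rangle$. The kernel of this map is a $p$-group. By the Schur--Zassenhaus theorem, $s$ then lifts to an element $\gamma$ of order $\ell$, unique up to conjugation by the kernel, and we can modify $g$ by $H'$ so that \eqref{e:pair} holds. By Lemma \ref{l:pair}, the map $l\mapsto lg$ is a bijection $Y_L\to Y_G^s$. It is equivariant for $\sT$ and for $H/H'=H^s/H'^s$.

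For an $\cO[\langle s\rangle]$-module $M$, the Brauer quotient $M(s)$ is the quotient of $M^s$ by $\fl M^s+(1+s+\dots+s^{\ell-1})M$. The Brauer quotient of a permutation module has the fixed points as a basis. Taking $\psi$-eigenspaces, we get $M_G(s)=M_L/\fl M_L$.

We check, following \cite{TV}, that this is $\cH$-linear. Let $f$ be a spherical function at $x$; we may assume that $g_x=1$. The value of the kernel of $f$ at two points of $Y_G^s$ is a sum over a subset of $G(K_x)/G(\cO_x)$. The element $\gamma$ acts on this subset and preserves the summand. Modulo $\ell$ only the fixed cosets contribute, and these lie in $L(K_x)/L(\cO_x)$. So $f$ acts on $M_G(s)$ as $f|_{L(K_x)}$. On the other hand, let $N$ be the unipotent radical of a parabolic subgroup with Levi factor $L$. The constant term of $f$ at $l$ is a power of $q_x^{1/2}$ times $\sum f(lu)$, summed over $u\in N(K_x)/N(\cO_x)$. Conjugation by $\gamma$ fixes only the trivial coset, and $q_x^{1/2}$ is a power of $q^n\equiv1$. So the constant term is congruent to $f|_{L(K_x)}$.

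Now let $\eta$ be a character of the prime-to-$\ell$ part of $\sT$. The module $M=M_{G,\fm}[\eta]$ is a direct summand of a permutation module for $\langle s\rangle$, so it is a sum of trivial and free modules \cite{Bro}. Hence
\[
\Tr(s;M)=\dim M(s)=\operatorname{rank}M_{L,\fm}[\eta].
\]
Multiplying by $\eta(t)$ and summing over $\eta$ gives the result.
\end{proof}

We will combine this with the following consequence of the definition of $w_G$. For $t\in\sT_v$ of order prime to $\ell$, a root is trivial on $st$ if and only if it is trivial on both $s$ and $t$. Therefore
\begin{equation}\label{e:w}
w_G(st)=\pm w_L(t),\qquad\text{with a sign independent of $t$.}
\end{equation}

\subsection{The inertial parameter}

We say that $q$ is \emph{rich} if, for every divisor $d>1$ of $n$, there are at least two primes $\ell>2n\#W$ modulo which $q$ has order $d$. If $q$ is rich, then so is $q^m$ for every $m$ prime to $n$. The idea of computing local parameters by Smith theory at several primes is due to Feng \cite{Fen} and Cotner--Feng \cite{CF}, who work in much greater generality. We include a short proof of the case we need.

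\begin{proposition}\label{p:inertia}
Assume that $q$ is rich. In the setting of Section \ref{s:local}, the restriction of $\sigma_{\pi(j,\xi)}$ to $I_v$ is conjugate to $\hxi$, for every place $\fl$.
\end{proposition}

\begin{proof}
We use induction on $\#\Phi$, the case of a torus being class field theory. The statement is local, so we may assume that $K=\FF_q(z)$, $S=\{0,\infty\}$ and $v=0$. Let $G_0$ be the reductive group over $\FF_q$ with maximal torus $T$ and roots $\Phi$. The pair $(G,j)$ is a twist of $(G_0,T)$ by a class in $H^1(K_v,T_{\rm ad})$. Every such class is represented by a cocycle of $\Gal(\FF_{q^n}/\FF_q)$ sending $F$ to $\lambda(z)$, with $\lambda\in X_*(T_{\rm ad})$. This cocycle is defined over $U$, so $(G,j)$ extends to a group scheme over $U$ containing $T$. We obtain a coherent datum.

Let $\ell$ be suitable. Take $(H_0,\psi_0)=(J_+,\psi_\xi)$, and let $H_\infty$ be a small congruence subgroup with $\psi_\infty=1$. Write $\pi_L(j,\xi)$ for the representation of $L(K_v)$ attached to $\xi$. If $H_\infty$ is small enough, the Poincar\'e series of a matrix coefficient of $\pi_L(j,\xi)$ is nonzero. So some cuspidal representation $\Pi'$ of $L(\bA)$ with $\Pi'_v=\pi_L(j,\xi)$ contributes to $M_{L,\fm}$ for some $\fm$. In the same way $\pi(j,\xi)$ can be globalized, so that \ref{P3} applies to it.

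Apply Proposition \ref{p:smith} with $t\in\sT_v$ of order prime to $\ell$, and divide by $w_L(t)$. By Proposition \ref{p:local} and \eqref{e:w}, both sides become linear combinations of characters of $t$. On the right the coefficient of $\xi$ is positive. Hence there is a representation $\Pi$ contributing to $M_{G,\fm}$ with $\Pi_v=\pi(j,\xi\delta)$, where $\delta$ has $\ell$-power order.

By \ref{P1} and Chebotarev's theorem, $\sigma_\Pi$ and $\sigma_{\Pi'}$ have congruent traces on $\Gamma_{2n}$ in every representation $V$ of $\hG$. The reductions of $\pi(j,\xi)$ and $\pi(j,\xi\delta)$ are isomorphic. Put $\rho=\sigma_{\pi(j,\xi)}|_{I_v}$. By \ref{P2} and the inductive hypothesis for $L$,
\[
\Tr(\rho(\gamma);V)\equiv\Tr(\hxi(\gamma);V)\pmod\fl\qquad\text{for all }\gamma\in I_v.
\]
Thus the prime-to-$\ell$ parts of the finite-order elements $\rho(\gamma)$ and $\hxi(\gamma)$ are conjugate. By \ref{P3}, this remains true when $\rho$ is formed at any other place, and it holds for at least two primes $\ell$.

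By Lemma \ref{l:conj}(a), we may conjugate $\rho$ so that $\rho=\hxi$ on $P_v$. Then $\rho(I_v)$ centralizes $\hxi(P_v)$, so it lies in $\hT$. Applying the lemma again, the prime-to-$\ell$ parts of the homomorphisms $\rho$ and $\hxi$ are equal for two different primes $\ell$. Hence $\rho=\hxi$.
\end{proof}

\section{Congruent cusp forms come from the torus}

From now on we fix $\cD$ and a generic $\theta$, and we take $(H_v,\psi_v)=(J_+,\psi_{\theta_v})$ for every $v\in S$. For $t\in\sT$ we write $w_G(t)=\prod_v w_G(t_v)$. In this section we assume:
\begin{equation}\label{e:good}
\begin{gathered}
\text{$q$ is rich, $\ell$ is suitable and prime to $\#\hth(\Gamma_{2n})$,}\\
\text{and $\beta\not\equiv1\!\!\pmod\fl$ for all $\beta\in\cB$.}
\end{gathered}
\end{equation}
Let $\fm\subset\cH$ be the maximal ideal defined by the elements $\hth(F_x)$ modulo $\fl$. Let $X$ be the group of Hecke characters of $\ell$-power order. Restricting parameters to $\Gamma_\infty$ embeds $X$ in $H^1(\overline U,\hT[\ell^\infty])^F$, so
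\begin{equation}\label{e:X}
\#X\le\big|\det\big(F-1;H^1(\overline U,\ZZ_\ell)\otimes X^*(T)\big)\big|_\ell^{-1}.
\end{equation}
The determinant is nonzero, since $H^1(\overline U)$ has weights $1$ and $2$.

\subsection{Rigidity}

\begin{proposition}\label{p:rigid}
Assume \eqref{e:good}. The cuspidal representations which contribute to $M_{G,\fm}$ are exactly those isomorphic to $\pi(\cD,\theta\chi)$ for some $\chi\in X$, and $\chi$ is unique. The same holds for $M_{L,\fm}$ and $\cD_s$.
\end{proposition}

\begin{proof}
We give the proof for $L$; the proof for $G$ is the same with $L=G$. Clearly $\pi(\cD_s,\theta\chi)$ contains $\psi$ and its Hecke eigenvalues belong to $\fm$. By Lemma \ref{l:conj}(a), its Satake parameters determine $\chi$.

Conversely, let $\Pi$ contribute to $M_{L,\fm}$ and put $\sigma=\sigma_\Pi$. Fix $v\in S$. By Propositions \ref{p:local} and \ref{p:inertia}, we may assume that $\sigma=\hth$ on $P_v$. On $\Gamma_{2n}$, the traces of $\sigma$ and $\hth$ are congruent in every representation of $\hG$. Therefore $R=\sigma(\ker\hth)$ is a pro-$\ell$ group. It is normal in $\sigma(\Gamma_1)$, of index prime to $\ell$. By the Schur--Zassenhaus theorem it has a complement containing $\sigma(P_v)$. Let $\sigma_0$ be the projection of $\sigma$ to this complement.

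For $\gamma\in\Gamma_{2n}$, the elements $\sigma_0(\gamma)$ and $\hth(\gamma)$ have order prime to $\ell$ and congruent traces, so they are conjugate in $\hG$. By Lemma \ref{l:conj}(a), $\sigma_0=\hth$ on $\Gamma_{2n}$. Thus
\[
\sigma(\Gamma_{2n})=R\rtimes A,\qquad\text{where }A=\hth(\Gamma_{2n}).
\]

We claim that $A$ centralizes $R$. After enlarging $\cO$, the compact group $R\rtimes A$ lies in the $\cO$-points of a reductive model of $\hL$. The connected centralizer in this model of a generic element $a\in A$ is a maximal torus with generic fiber $\hT$. The image of $R$ in the special fiber is unipotent and normalized by $A$. By the theorem of Borel and Tits \cite{BT}, it lies in the unipotent radical of a parabolic subgroup containing $A$. This parabolic subgroup contains the reduction of $\hT$, because $a$ is regular. Now filter the unipotent radical by root subgroups and the kernel of reduction by congruence subgroups. We see that every nontrivial simple $A$-constituent of the Frattini quotient of $R$ embeds in $\overline\FF_\ell(\alpha^\vee)$ for some $\alpha\in\Phi$.

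If $A$ acts nontrivially on $R$, then it acts nontrivially on the Frattini quotient, as $\ell\nmid\#A$. We then get a nonzero $A$-equivariant homomorphism $R\to\overline\FF_\ell(\alpha^\vee)$. By inflation it gives a nonzero class in $H^1(\Gamma_{2n},\overline\theta_\alpha)$, where $\overline\theta_\alpha$ is the reduction of $\theta_\alpha$. Since $\overline\theta_\alpha$ is nontrivial on $\Gamma_\infty$, this group embeds in the $F^{2n}$-invariants of $H^1(\overline U,\overline\theta_\alpha)$. For the same reason, and because $U$ is affine, $H^1(\overline U,\overline\theta_\alpha)$ is the reduction of a lattice in $H^1(\overline U,\theta_\alpha)$. So some $\beta\in\cB$ is congruent to $1$, contradicting \eqref{e:good}. This proves the claim.

Hence $R\subset\hT$. By Lemma \ref{l:conj}(b) we may assume that $\sigma_0=\sigma_\theta$, so that $\sigma$ is the product of $\sigma_\theta$ and a cocycle with values in $R$. By class field theory, this cocycle is the parameter of some $\chi\in X$. Thus $\sigma$ is conjugate to $\sigma_{\theta\chi}$, which determines $\Pi_x$ for $x\in U$. For $v\in S$, the component $\Pi_v$ is attached to a character $\xi$ which agrees with $\theta_v$ on $T_v^+$. By Proposition \ref{p:inertia}, $\hxi$ is conjugate to $\sigma_{\theta\chi}|_{I_v}$. They agree on $P_v$, so they are equal, and $\xi=\theta_v\chi_v$.
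\end{proof}

\subsection{The formula on average}

\begin{corollary}\label{c:average}
Assume \eqref{e:good}, and assume Theorem \ref{t:main} for smaller root systems. Then
\[
\sum_{\chi\in X}\mu(\cD,\theta\chi)=\nu(\cD)\cdot\#X.
\]
In particular, $\mu(\cD,\theta)\le\#X$ and $\mu(\cD,\theta)\equiv\nu(\cD)\pmod{\ell-1}$.
\end{corollary}

\begin{proof}
The element $s$ lies in $T(K)$ and is a unit outside $S$, so $\prod_{v\in S}(\theta_v\chi_v)(s)=1$ for all $\chi\in X$. By Propositions \ref{p:local} and \ref{p:rigid}, the case $t=1$ of Proposition \ref{p:smith} reads
\[
w_G(s)\sum_{\chi\in X}\mu(\cD,\theta\chi)=w_L(1)\sum_{\chi\in X}\mu(\cD_s,\theta\chi).
\]
If \eqref{e:pair} has no solution, then the right side is to be read as zero, and $\nu(\cD)=0$. Otherwise we take absolute values and use \eqref{e:w} to see that the two sums are equal. The eigenvalues of $F^{2n}$ on $H^1(\overline U,(\theta\chi)_\alpha)$ are congruent to elements of $\cB$, whereas $q^n\equiv1$. So $\theta\chi$ satisfies \eqref{e:H}, and $\mu(\cD_s,\theta\chi)=\nu(\cD_s)=\nu(\cD)$ by induction and Lemma \ref{l:pair}.

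For the congruence, note that the space of cusp forms is defined over $\QQ$. An automorphism $\tau$ of $\overline\QQ$ which fixes the roots of unity of order prime to $\ell$ also fixes $q^{1/2}$, so it carries $\pi(\cD,\theta\chi)$ to $\pi(\cD,\theta\chi^\tau)$. The orbit of any $\chi\ne1$ under these automorphisms has cardinality divisible by $\ell-1$, and $\#X\equiv1\pmod{\ell-1}$.
\end{proof}

\section{Varying the constant field}\label{s:descent}

Let $\Gamma_0$ be the finite group $\Gamma_1/\ker\hth$. In this section we use the form $\hG\rtimes\Gamma_0$ of the $L$-group. Fix a multiple $N$ of $\#\Gamma_0$ and of the degrees of the places in $S$, such that $G$ splits over $K^{(N)}$. Note that $2n\mid N$. We will later replace $N$ by a multiple. \emph{The letter $m$ always denotes a positive integer with $m\equiv1\pmod N$.}

Let $M_m$ be the space of $\overline\QQ$-valued automorphic forms defined like $M_G$, for the base change of $\cD$ to $K^{(m)}$ and the character $\theta_m=\theta\circ\Nm$. For a character $\delta$ of the group $\sT$ of $K^{(m)}$, consider the representation obtained from $\pi(\cD,\theta_m)$ by replacing $\theta_{m,v}$ with $\theta_{m,v}\delta_v$ at each $v\in S$. Let $\mu_m(\delta)$ be its cuspidal multiplicity, and put $\mu_m=\mu_m(1)$. Our goal is to compute $\mu_1$.

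\subsection{Traces are power sums}

A function of $m$ is a \emph{power sum} if it has the form $\sum_ic_i\lambda_i^m$, a finite sum with $\lambda_i\ne0$.

\begin{lemma}\label{l:support}
There is an open substack of finite type of $\Bun_\cG$ over which the elements of $M_m$ are supported for all $m$.
\end{lemma}

\begin{proof}
This is Harder's theorem on the support of cusp forms \cite{Har74}; we recall the argument to see that it is uniform in $m$. Choose a reductive model of $G$ over $C_{\FF_{q^N}}$. An adelic point $g$ defines a torsor under this model. Call a parabolic subgroup over $K\overline\FF_q$ \emph{$c$-deep} at $g$ if all slopes of the Lie algebra of its unipotent radical, viewed as a vector bundle, exceed $c$. Reduction theory over $\overline\FF_q$ \cite{Har69,Beh} gives two facts. In each connected component, the torsors without a $c$-deep maximal parabolic subgroup form a bounded family. For large $c$, all $c$-deep maximal parabolic subgroups contain the canonical parabolic subgroup.

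Let $g$ be an adelic point over $K^{(m)}$, and let $P$ be a $c$-deep maximal parabolic subgroup. The model has finitely many Galois conjugates, so all conjugates of $P$ under $F^m$ are $(c-c_0)$-deep, with $c_0$ independent of $m$. For large $c$, their intersection is therefore a proper parabolic subgroup over $K^{(m)}$. By Riemann--Roch, for $c$ large in terms of the genus and the level, the value at $g$ of any function of our level equals that of its constant term along this subgroup. So cusp forms vanish at $g$. Finally, since the center of $G$ is anisotropic, only finitely many components of $\Bun_\cG$ are stable under $F^m$, and they do not depend on $m$.
\end{proof}

For a virtual representation $\cV$ of $\hG\rtimes\Gamma_0$ and a closed point $x$ of $U_{\FF_{q^m}}$, let $T_{\cV,x}$ be the Hecke operator with eigenvalue $\Tr(\sigma_\Pi(F_x);\cV)$ on $\Pi$. We call a family $(h_m)$ of operators \emph{uniform} if it is a fixed polynomial in the operators $\sum_{\deg x=k}T_{\cV,x}$, for finitely many fixed pairs $(k,\cV)$. Here degrees are taken over $\FF_{q^m}$.

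\begin{proposition}\label{p:power}
If $(h_m)$ is uniform and $t\in\sT$, then $\Tr(t\,h_m;M_m)$ is a power sum. The expression is valid for all $m$, including $m=1$.
\end{proposition}

\begin{proof}
Since $T_{\cV,x}T_{\cV',x}=T_{\cV\otimes\cV',x}$, we may assume that $h_m=\sum T_{\cV_1,x_1}\cdots T_{\cV_r,x_r}$, where the $\cV_i$ are irreducible and the sum is over distinct points $x_i$ of given degrees $k_i$. Let $Z\subset U^{k_1+\dots+k_r}$ be the complement of the diagonals, and let $\tau$ permute each block of $k_i$ coordinates cyclically. The fixed points of $\tau F^m$ on $Z$ are the tuples $(x_i)$ together with a geometric point above each $x_i$.

Let $Y$ be the moduli space of $\cG$-torsors in the open substack of Lemma \ref{l:support} with a level structure at $S$. We take the level deep enough that $Y$ is a scheme and $\psi$ is trivial on the level subgroup. By the Hasse principle, $M_m$ is a space of functions on $Y(\FF_{q^m})$. Modulo the level subgroup, $\prod_vJ_+$ is the group of $\FF_{q^m}$-points of a connected unipotent group $\mathbb J$ over $\FF_q$. The characters $\psi^{-1}$, for all $m$, are the trace functions of one rank-one sheaf $\mathcal L$ on $\mathbb J$, namely the pullback of a Lang sheaf from a commutative quotient.

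Consider the scheme of finite type which classifies a point $z\in Z$, a point $y\in Y$, an element $u\in\mathbb J$, and a modification from $y$ to $yut$ at $z$ which is bounded by $\boxtimes_i\cV_i^{\boxtimes k_i}$ and preserves the level structure. It carries the tensor product of $\mathcal L$ with the Satake sheaf of this representation \cite[Section 12]{Laf}, and $\tau$ acts on both the scheme and the sheaf. Compute $\Tr(t\,h_m;M_m)$ by summing the kernel of $t\,h_m$, composed with the projector onto the $\psi$-eigenspace, over the diagonal. The result is the sum of the local traces of $\tau F^m$ on our sheaf, divided by $\pm k_1\cdots k_r\,q^{m\dim\mathbb J}$, with a sign independent of the odd integer $m$. By the Grothendieck--Lefschetz formula this is a power sum, because $\tau$ has finite order and commutes with $F$.
\end{proof}

\subsection{Isolating the parameter}

\begin{proposition}\label{p:isolate}
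There are power sums $u_t(m)$, for $t\in\sT$, and a nowhere vanishing power sum $Q(m)$, such that
\[
u_t(1)=Q(1)\sum_\delta\mu_1(\delta)\delta(t),\qquad\text{and}\qquad u_t(m)=Q(m)\,\mu_m\quad\text{if $q^m$ is rich.}
\]
\end{proposition}

\begin{proof}
Fix any place $\fl$. Let $V$ run over a finite set of representations which generate the representation ring of $\hG$, and let $\lambda$ run over the weights of $V$. For a parameter $\sigma$ of $\Gamma_m$, consider the sheaf $(V\circ\sigma)\otimes(\lambda\circ\hth)^{-1}$ on $U_{\FF_{q^{2nm}}}$. Let $x_1,\dots,x_e$ and $y_1,\dots,y_c$ be the eigenvalues of $F^{2nm}$ on its $H_c^2$ and $H_c^1$. Let $a$ be the value of $e$ for $\sigma=\sigma_\theta$, that is, the multiplicity of $\lambda\circ\hth$ in $V\circ\hth$ on $\Gamma_\infty$.

For $\sigma=\sigma_\Pi$, the quantity $p_k=\sum x_i^k-\sum y_j^k$ is the eigenvalue on $\Pi$ of a uniform family. Indeed, let $\cV$ be the induction of $V\boxtimes\lambda^{-1}$ from $\hG\times\hth(\Gamma_{2n})$ to $\hG\rtimes\Gamma_0$, and let $\Psi^i$ be the Adams operations. By the Lefschetz formula, $2n\,p_k$ is the eigenvalue of
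\[
\sum_{i\mid 2nk}\ i\sum_{\deg x=i}T_{\Psi^{2nk/i}\cV,\,x}.
\]

If $q^m$ is rich and $\Pi$ contributes to $M_m$, then $\sigma_\Pi|_{P_v}$ is conjugate to $\hth|_{P_v}$ by Proposition \ref{p:inertia}. So $c$ is bounded independently of $m$ and $\Pi$, by the Grothendieck--Ogg--Shafarevich formula. Choose $b$ larger than this bound, and larger than the values of $c$ for $\sigma_\theta$ and for the finitely many $\Pi$ contributing to $M_1$.

The supersymmetric Schur function of the rectangle with $a$ rows of length $b$ is a universal polynomial in the $p_k$. For $c<b$, it vanishes if $e<a$, and it equals
\begin{equation}\label{e:schur}
\prod_ix_i^{b-c}\prod_{i,j}(x_i-y_j)
\end{equation}
if $e=a$ \cite[Section 6]{BR}. Let $h_m$ be the uniform family given by the product of these Schur functions over all $(V,\lambda)$.

Suppose that $m=1$ or $q^m$ is rich, and that $h_m$ is nonzero on some $\Pi$ contributing to $M_m$. Then $e\ge a$ for all $(V,\lambda)$. Comparing dimensions, we get $V\circ\sigma_\Pi\cong V\circ\hth$ on $\Gamma_\infty$ for all $V$. By Lemma \ref{l:conj}, $\sigma_\Pi$ is conjugate to $\sigma_\theta|_{\Gamma_m}$. The eigenvalue $Q(m)$ of $h_m$ on this parameter is the product of the expressions \eqref{e:schur}, in which $x_i$ and $y_j$ are the $m$th powers of their values for $m=1$. It is a power sum, and it never vanishes because $|x_i|>|y_j|$ by Weil's theorem.

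For $t\in\sT$, the numbers $\theta(t)$ and $w_G(t)$ are replaced by their $m$th powers over $K^{(m)}$. So Proposition \ref{p:local} gives, for these $m$,
\[
\Tr(t\,h_m;M_m)=\big(\theta(t)w_G(t)\big)^m\,Q(m)\sum_\delta\mu_m(\delta)\delta(t).
\]
Put $u_t(m)=(\theta(t)w_G(t))^{-m}\Tr(t\,h_m;M_m)$, which is a power sum by Proposition \ref{p:power}. If $q^m$ is rich, then $\mu_m(\delta)=0$ for $\delta\ne1$, by Proposition \ref{p:inertia} and Lemma \ref{l:conj}(a).
\end{proof}

\subsection{Choosing the prime}

The next lemma is the only place where we use \eqref{e:H} for $\theta$ itself.

\begin{lemma}\label{l:primes}
Assume \eqref{e:H}. There are infinitely many primes $\ell$ for which one can find $\fl$ and $m$ such that \eqref{e:good} holds over $K^{(m)}$.
\end{lemma}

\begin{proof}
Over $K^{(m)}$, the numbers $q$ and $\beta\in\cB$ are replaced by their $m$th powers. Let $d$ be the order of an eigenvalue of $\varphi$ on the coroot lattice. Let $B\subset\overline\QQ^\times$ be the group generated by $q$ and $\cB$. We first construct a character $\omega$ of $B$ of finite order such that
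\[
\omega(\zeta)=\zeta\ \text{ for }\zeta\in B_{\rm tors},\qquad\omega(q)\text{ has order }d,\qquad\omega(\beta)\neq1\ \text{ for }\beta\in\cB.
\]
The characters satisfying the first two conditions form a nonempty finite union of torsion cosets of a torus. Choose one of these cosets. If no nontrivial power of $\beta$ is a power of $q$, then $\omega(\beta)$ is a nonconstant function on it. Otherwise $\beta=\zeta q^n$ with $\zeta\in B_{\rm tors}$, and $\omega(\beta)=\zeta\neq1$ by \eqref{e:H}. Torsion points are dense in the coset, so $\omega$ exists.

Let $N'$ be a common multiple of $N$ and the order of $\omega$. Choose two large primes $r_1,r_2\equiv1\pmod{N'}$. By Zsigmondy's theorem, for each divisor $d'>1$ of $n$ there is a prime, necessarily larger than $r_i$, modulo which $q$ has order $d'r_i$. Hence $q^m$ is rich whenever $r_1r_2\mid m$.

The group $B'=\{x\,\omega(x)^{-1}:x\in B\}$ is finitely generated and torsion-free, so a basis of $B'$ generates a Zariski dense subgroup of a split torus. By Perucca's theorem \cite[Main Theorem 1]{Per}, there are therefore infinitely many primes $\ell$ with a place $\fl$ such that the reduction of $B'$ modulo $\fl$ has order prime to $N'$. Choose $m\equiv1\pmod{N'}$ divisible by this order and by $r_1r_2$. Then $x^m\equiv\omega(x)\pmod\fl$ for all $x\in B$. For large $\ell$, this gives \eqref{e:good}.
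\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

Assume that $\Phi\ne\varnothing$ and that the theorem holds for smaller root systems. Consider the multiplicative group generated by the numbers $\lambda_i$ which occur in the power sums $u_t$ and $Q$. Enlarge $N$ so that it kills the torsion of this group. By the Skolem--Mahler--Lech theorem, for any constant $c$, the power sum $u_t(m)-cQ(m)$ vanishes either for finitely many $m\equiv1\pmod N$ or for all of them.

Let $\fl$ and $m_1$ be as in Lemma \ref{l:primes}. Suppose that $m\equiv m_1$ modulo a sufficiently divisible integer. Then \eqref{e:good} still holds over $K^{(m)}$, and the bound \eqref{e:X} for $K^{(m)}$ equals the bound for $K^{(m_1)}$. By Corollary \ref{c:average} and Lemma \ref{l:gerbe}, the integers $\mu_m$ for these $m$ are bounded and congruent to $\nu(\cD)$ modulo $\ell-1$. Some value $c$ therefore occurs infinitely often. By Proposition \ref{p:isolate} and the choice of $N$, we have $u_t(m)=cQ(m)$ for all $m$. Taking $m=1$ gives
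\[
\sum_\delta\mu_1(\delta)\delta(t)=c\qquad\text{for all }t\in\sT,
\]
and hence $\mu(\cD,\theta)=\mu_1=c$. So $\mu(\cD,\theta)\equiv\nu(\cD)\pmod{\ell-1}$. This holds for infinitely many primes $\ell$, and therefore $\mu(\cD,\theta)=\nu(\cD)$. \qed

\section{Conjectures}\label{s:conj}

\subsection{Vanishing central values}

We do not know how to remove the hypothesis \eqref{e:H}. If $q^n\in\cB$, then \eqref{e:good} fails for every suitable prime over every $K^{(m)}$, and we cannot rule out congruences with cusp forms that do not come from $T$.

Sometimes this is forced. Call a root $\alpha$ \emph{symmetric} if $-\alpha$ lies in its $\varphi$-orbit, and let $N_\alpha$ be the degree of the $L$-function of $\theta_\alpha$. If $\alpha$ is symmetric, then by Poincar\'e duality the eigenvalues of $F^n$ on $H^1(\overline U,\theta_\alpha)$ are stable under $b\mapsto q^n/b$. So \eqref{e:H} fails whenever $N_\alpha$ is odd. In that case we expect the formula itself to change. Put
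\[
\epsilon_\theta=\sum_\alpha N_\alpha\,\alpha^\vee\in\Lambda/(\varphi-1)\Lambda,
\]
where the sum is over representatives of the $\varphi$-orbits of symmetric roots. The class of each such coroot is killed by $2$.

\begin{conjecture}\label{c:sign}
Let $\cD$ be a datum and let $\theta$ be any generic Hecke character. Then $\mu(\cD,\theta)=1$ if $\epsilon_\cD=\epsilon_\theta$, and $\mu(\cD,\theta)=0$ otherwise.
\end{conjecture}

\subsubsection{Evidence}

If \eqref{e:H} holds, then $N_\alpha$ is even for every symmetric root. So $\epsilon_\theta=0$, and the conjecture is Theorem \ref{t:main}. In general our evidence is only heuristic. Over $K^{(n)}$, the parameter $\sigma_\theta$ belongs to an Eisenstein series. Its functional equation with respect to $\varphi$ shifts the degrees of $T$-bundles by $\sum N_\alpha\alpha^\vee$, summed over the positive roots which $\varphi^{-1}$ makes negative. The class of this sum is $\epsilon_\theta$, and $\epsilon_\cD-\epsilon_\theta$ is the obstruction to finding a degree which is preserved by Frobenius.

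\end{document}
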